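# A Hirzebruch–Riemann–Roch theorem for tropical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** López de Medrano, Rincón and Shaw conjectured that the Todd genus of a compact tropical manifold equals its topological Euler characteristic. They proved this for surfaces with a Delzant face structure. We prove it in every dimension, with no hypothesis of face structure, projectivity or realizability. It is a special case of a Riemann–Roch formula for arbitrary line bundles. We also prove Hirzebruch's $\chi_y$ formula for tropical Hodge numbers and Tsutsui's conjecture on complements of divisors. The main idea is to treat Grothendieck weights as constructible functions and integrate them against the Euler characteristic.

## 1. Introduction

Let $\mathbb T=\mathbb R\cup\{-\infty\}$, and let $B(M)$ be the support of the Bergman fan of a loopless matroid $M$. A *tropical manifold* has charts in spaces $B(M)\times\mathbb T^s$, with integral affine transition maps [LRS, §2]. Throughout, $X$ is a compact tropical manifold of dimension $d$.

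The rational tropical cohomology $H^{p,q}(X)=H^q(X,\Omega^p)$ satisfies Poincaré duality [JRS, GS1]. Let $c_k(X)\in H^{k,k}(X)$ be dual to the Chern–Schwartz–MacPherson cycle $\operatorname{csm}_{d-k}(X)$ of [LRS]. Define $\operatorname{td}(X)$ and $\operatorname{ch}(\Omega^p)$ by the usual polynomials in the $c_k(X)$. For a divisor $D$, put
$$\operatorname{RR}(X;D)=\int_X e^{c_1(D)}\operatorname{td}(X).$$

**Conjecture 1** [LRS, Conjecture 6.13]. $\operatorname{RR}(X;0)=\chi(X)$.

A tropical submanifold $D\subset X$ is in *moderate position* if, at each point of $D$, the lineality space of the local cone of $D$ is a proper subspace of that of $X$.

**Conjecture 2** [T2]. If $D$ is a codimension-one submanifold in moderate position, then $\operatorname{RR}(X;D)=\chi(X\setminus D)$.

**Previous results.** For curves, both statements are elementary. For surfaces, Conjecture 1 is Noether's formula. Shaw proved it for surfaces built from toric ones by sums and modifications [Sh], and Cartwright proved an analogue for two-dimensional tropical complexes [Ca]. The best general results I know are for surfaces admitting a Delzant face structure: [LRS, Theorem 6.3] proves Conjecture 1 for them, and [T2] proves Conjecture 2. For integral affine manifolds, Conjecture 1 says that $\chi(X)=0$, which follows from Sullivan's theorem [Su]. Tsutsui also proved a Riemann–Roch formula for curves and Hessian integral affine manifolds [T1].

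**New results.** Our Cartier divisors have real-valued local equations, and every line bundle comes from such a divisor (Lemma 5.1). Near a point $x$, a local equation of $D$ defines a line bundle on the toric variety of a sufficiently fine unimodular fan supported on $B(M)$. Write its $K$-class as an integer combination of structure sheaves of orbit closures, and let $\chi_x(D)$ be the sum of the coefficients. Section 3 shows that this is well defined. Note that $\chi_x(0)=1$.

We write $\int d\chi$ for integration of constructible functions against the compactly supported Euler characteristic.

**Theorem A.** *For every Cartier divisor $D$ on $X$,*
$$\operatorname{RR}(X;D)=\int_X\chi_x(D)\,d\chi(x).$$
*In particular $\operatorname{RR}(X;D)$ is an integer, Conjecture 1 holds in all dimensions, and Noether's formula holds for all compact tropical surfaces.*

**Theorem B.** *For every $p$,*
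$$\sum_q(-1)^q\dim H^{p,q}(X)=\int_X\operatorname{ch}(\Omega^p)\operatorname{td}(X).$$

**Theorem C.** *Conjecture 2 holds in all dimensions.*

**Method.** A Grothendieck weight, introduced by Shah [Sa], records a $K$-class as a function on the cones of a fan. Wang [W] developed this theory for matroids. There the structure sheaf has the constant weight $1$, and the balancing condition is an identity between alternating sums over half-spaces.

We read these sums as Morse indices. This shows that the Euler integral of a Grothendieck weight is unchanged by fractional twists. Averaging over all torsion twists then produces the Todd class. The averaging follows Sullivan's use of torsion sections [Su], and its local form is Thomsen's decomposition of the toric Frobenius pushforward [Th].

## 2. Conventions and quoted results

Each $x\in X$ has a *centred chart*, identifying a neighbourhood of $x$ with a neighbourhood of $(0,-\infty,\dots,-\infty)$ in $C\times\mathbb T^s$. Here $s=s(x)$, and the local cone is $C=B(M)$ for a matroid $M$ of rank $r=d-s+1$ on a set $E$. The coordinates on $\mathbb T^s$ are $\eta_1,\dots,\eta_s$. We use the following sheaves, described by their germs in centred charts:

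- $\mathrm{Aff}$: integral affine functions on $C$;
- $\mathcal L=\mathrm{Aff}+\sum\mathbb Z\eta_i$;
- $\mathcal P$: continuous functions on $C$ that are affine with rational slopes on the cones of some rational fan;
- $\mathcal P_{\mathbb Z}\subset\mathcal P$: those with integer slopes;
- $\mathcal R=\mathcal P+\sum\mathbb Q\eta_i$.

The $\eta_i$ are well defined up to permutation and addition of elements of $\mathrm{Aff}$, so these sheaves are intrinsic. For $f=f_0-\sum u_i\eta_i$ with $f_0\in\mathcal P_x$, we call the $u_i$ the *boundary slopes* of $f$. A Cartier divisor is a global section of $\mathcal P_{\mathbb Z}/\mathrm{Aff}$. Convex functions give effective divisors.

A *fan on $C$* is a unimodular fan $\Sigma$ with support $C$. Write $v_\rho$ for its primitive ray generators, $\Sigma^\sigma$ for its star fans, and $Y_\Sigma$ for its toric variety. Supports of star fans and of products of such fans are again isomorphic to Bergman supports. Let $\varphi_\rho$ be the conewise linear function equal to $1$ at $v_\rho$ and $0$ on the other rays.

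Let $A(\Sigma)$ be the rational Chow ring of $Y_\Sigma$, and put $A(C)=\varinjlim A(\Sigma)$. A conewise linear function $f$ has class $[f]=\sum f(v_\rho)[V(\rho)]$. We identify $K(Y_\Sigma)_{\mathbb Q}$ with $A(\Sigma)$ by the Chern character. The classes
$$z_\sigma=[\mathcal O_{V(\sigma)}]=\prod_{\rho\subset\sigma}\bigl(1-e^{-[\varphi_\rho]}\bigr)$$
span $K(Y_\Sigma)$.

We use the following known results.

**(R1)** [AHK, GS2]. The ring $A(\Sigma)$ satisfies Poincaré duality. The map $a\mapsto a\cap[C]$ identifies $A(C)$ with the intersection ring of fan cycles in $C$ with rational weights. We write $\deg a$ for the weight of the zero-dimensional part.

**(R2)** [AP, Theorem 1.6]. The following sequence, whose later arrows are signed sums of Gysin maps, is exact:
$$0\to\Omega^p_{C,0}\to\bigoplus_{\dim\sigma=p}A^0(\Sigma^\sigma)\to\bigoplus_{\dim\sigma=p-1}A^1(\Sigma^\sigma)\to\cdots\to A^p(\Sigma)\to0.$$

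**(R3)** On the permutohedral variety, the tautological $K$-classes $S,Q$ of $M$ have ranks $r$ and $|E|-r$, and $S+Q$ is trivial. By [BEST], $c_{\rm top}(Q)=[C]$ and $c(S)\cap[C]=\sum_k\operatorname{csm}_k(M)$. By [W, §9],
$$\chi(z_\sigma\,\lambda_{-1}Q^\vee)=\begin{cases}1&\sigma\subset C,\\0&\text{otherwise,}\end{cases}\qquad \chi(\lambda_yS^\vee\,\lambda_{-1}Q^\vee)=y^rT_M(1+1/y,0),$$
where $T_M$ is the Tutte polynomial.

**(R4)** [Z]. The stalk $\Omega^\bullet_x$ is the projective Orlik–Solomon algebra of $M$. Hence
$$(1+y)\sum_p y^p\dim\Omega^p_x=y^rT_M(1+1/y,0).$$

**(R5)** [GS1, §5]. The cycle class map respects cross products, and $\operatorname{cyc}(D\cdot Z)=c_1(D)\cap\operatorname{cyc}(Z)$ for Cartier divisors $D$.

## 3. Grothendieck weights as local Euler characteristics

Call a fan $\Sigma$ on $C$ *good* if the constant function $1$ is a Grothendieck weight on it. This means that there is a linear map $\chi_\Sigma:A(\Sigma)\to\mathbb Q$ with $\chi_\Sigma(z_\sigma)=1$ for all $\sigma$.

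If $\pi$ is the toric morphism of a subdivision, and $\sigma$ is the smallest cone containing $\sigma'$, then in $K$-theory
$$\pi_*z_{\sigma'}=z_\sigma.\tag{1}$$

**Lemma 3.1.** *Let $Y$ be a smooth complete toric variety whose fan refines the permutohedral fan, and let $\Sigma$ be the subfan supported on $C$. Then $\Sigma$ is good, and*
$$\chi_\Sigma(a|_{Y_\Sigma})=\chi(Y,a\,\lambda_{-1}Q^\vee).$$
*In particular, every fan on $C$ has a good refinement.*

*Proof.* By (1) and (R3), the right side sends $z_\sigma$ to $1$ if $\sigma\in\Sigma$ and to $0$ otherwise. The $z_\sigma$ with $\sigma\notin\Sigma$ span the kernel of the surjection $K(Y)\to K(Y_\Sigma)$. ∎

For a conewise linear $f$ with rational slopes, put $\mathcal O\lfloor f\rfloor=\mathcal O\bigl(\sum\lfloor f(v_\rho)\rfloor V(\rho)\bigr)$. For $a\in A(C)$, define
$$\chi_C(a;f)=\chi_\Sigma(a\,\mathcal O\lfloor f\rfloor),$$
using any good fan on which $a$ and $f$ are defined.

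This does not depend on the fan. For a refinement $\pi:Y_{\Sigma'}\to Y_\Sigma$ of good fans, (1) gives $\chi_{\Sigma'}=\chi_\Sigma\pi_*$. Moreover $R\pi_*\mathcal O_{\Sigma'}\lfloor f\rfloor=\mathcal O_\Sigma\lfloor f\rfloor$. Indeed, over the affine chart of $\sigma$, the sections of both sheaves are spanned by the characters $\ell$ with $\ell+f\ge0$ on $\sigma$. Higher cohomology vanishes by Demazure vanishing for $\mathbb Q$-divisors [CLS, §9.3].

So $\chi_C$ depends only on $C$ and its lattice of integral linear functions. It is unchanged when such a function is added to $f$. Products of good fans are good, and $\chi_C$ is multiplicative under products. For the linear function of slope $u$ on $\mathbb R$, its value is
$$\chi\bigl(\mathbb P^1,\mathcal O(\lfloor u\rfloor+\lfloor-u\rfloor)\bigr)=\begin{cases}1&u\in\mathbb Z,\\0&u\notin\mathbb Z.\end{cases}\tag{2}$$

For $w\in C$, let $\chi_w(a;f)$ be the same invariant computed from the germs of $C$, $a$ and $f-f(w)$ at $w$.

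**Lemma 3.2.** *Let $\Sigma$ be a good fan on which $a$ and $f$ are defined, and let $w$ lie in the relative interior of $\sigma\in\Sigma$. If $f(v_\rho)\in\mathbb Z$ for every ray $\rho$ of $\sigma$, then*
$$\chi_w(a;f)=\chi_\Sigma(a\,\mathcal O\lfloor f\rfloor\,z_\sigma).$$
*Otherwise $\chi_w(a;f)=0$.*

*Proof.* The fan $\Sigma^\sigma$ is good: compose $\chi_\Sigma$ with the $K$-theoretic pushforward from $V(\sigma)$. A splitting of the lattice identifies the local cone at $w$ with $|\Sigma^\sigma|\times\mathbb R^{\dim\sigma}$. The germ of $a$ is the pullback of $a|_{V(\sigma)}$. The germ of $f$ is the sum of a function $f'$ on the first factor and a linear function with slopes $f(v_\rho)$, $\rho\subset\sigma$, on the second.

If one of these slopes is not an integer, (2) gives zero. Otherwise we may subtract an integral linear function and assume $f|_\sigma=0$. Then $\mathcal O\lfloor f\rfloor|_{V(\sigma)}=\mathcal O\lfloor f'\rfloor$, and the projection formula gives the claim. ∎

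**Lemma 3.3.** *Let $\xi$ range over the integral linear functions on $C$ modulo $m$. As $m\to\infty$, the average of $\chi_C(a;\xi/m)$ tends to $\deg(a\operatorname{td}(S))$.*

*Proof.* Choose $Y$ as in Lemma 3.1, fine enough that $a$ extends to it, and let $n=\dim Y$. We may average over the characters of $Y$ modulo $m$, since they surject onto the given group.

Let $F:Y\to Y$ be the toric $m$-th power map. Sorting monomials by their exponents modulo $m$ gives $F_*\mathcal O=\bigoplus_\xi\mathcal O\lfloor\xi/m\rfloor$. With $b=a\,\lambda_{-1}Q^\vee$, the average is therefore $m^{-n}\chi(Y,F^*b)$. Since $F^*$ acts by $m^k$ in degree $k$, Riemann–Roch on $Y$ shows that the limit is $\int_Yb$.

Finally,
$$\operatorname{ch}\lambda_{-1}Q^\vee=c_{\rm top}(Q)\operatorname{td}(Q)^{-1}=[C]\operatorname{td}(S).$$
The first equality holds for every matroid because it holds equivariantly at each torus-fixed point. ∎

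## 4. From cycles to cohomology

We need to know that local products of cycles compute cup products. For this we construct a multiplicative resolution of $\Omega^\bullet$.

A section $f$ of $\mathcal R$ has a locally constant differential on a dense open set of points near which $X$ is isomorphic to $\mathbb R^d$. Write $df$ for this differential in $\bigwedge^1T^*$, and $\delta f$ for its copy in $\operatorname{Sym}^1T^*$. Inside the sheaf of generically defined sections of $\bigwedge T^*\otimes\operatorname{Sym}T^*$, let $\mathcal W$ be the sheaf of $\mathbb Q$-algebras they generate.

Give $df$ bidegree $(1,0)$ and $\delta f$ bidegree $(1,1)$. The Koszul differential is the odd derivation $\partial$ with $\partial(df)=\delta f$ and $\partial(\delta f)=0$. It descends to
$$\mathcal D=\mathcal W/(\delta\ell:\ell\in\mathrm{Aff}).$$
Put $\Delta_i=\delta\eta_i$. This local section of $\mathcal D$ is supported on $\{\eta_i=-\infty\}$ and depends only on that boundary branch.

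**Lemma 4.1.** *The complex $\mathcal D^{p,\bullet}$ is a resolution of $\Omega^p$. The stalk of $\mathcal B=\bigoplus_k\mathcal D^{k,k}$ at $x$ is $A(C)[\Delta_1,\dots,\Delta_s]$.*

*Proof.* Fix a fan $\Sigma$ on $C$. A monomial in the $d\varphi_\rho$ and $\delta\varphi_\rho$ vanishes unless its rays lie in one cone. The remaining monomials are linearly independent, as one sees by restricting to maximal cones. So these elements generate the direct sum, over $\sigma$, of $d\varphi_\sigma=\bigwedge_{\rho\subset\sigma}d\varphi_\rho$ times the Stanley–Reisner ring of the closed star of $\sigma$. Dividing by linear functions gives
$$\mathcal D_x=\varinjlim_\Sigma\Bigl(\bigoplus_{\sigma\in\Sigma}d\varphi_\sigma\,A(\Sigma^\sigma)\Bigr)\otimes\bigwedge[d\eta_1,\dots,d\eta_s]\otimes\mathbb Q[\Delta_1,\dots,\Delta_s].$$
On the first factor, $\partial$ is the differential of (R2). The other two factors form a Koszul complex with cohomology $\mathbb Q$. ∎

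The inclusion $\Omega^\bullet\to\mathcal D$ is multiplicative, and sections of $\mathcal B$ are closed. We therefore get a ring homomorphism
$$\operatorname{cl}:\Gamma(X,\mathcal B)\to\bigoplus_kH^{k,k}(X)$$
that kills $\partial$-exact global sections. A section supported on a closed set gives a class with supports in that set.

For a Cartier divisor $D=(f_\mu)$, the class $\operatorname{cl}(\delta f)$ is represented, up to a universal sign, by the Čech cocycle $df_\mu-df_\nu$. We absorb this sign into $\operatorname{cl}$, so that $\operatorname{cl}(\delta f)=c_1(D)$. All power series below are truncated above degree $d$.

Let $\mathcal A\subset\mathcal B$ be the subsheaf generated by $\delta\mathcal P$, so that $\mathcal A_x=A(C)$. For $f\in\mathcal R$ with boundary slopes $u_i$, put
$$[f]=\delta f+\sum u_i\Delta_i=\delta f_0\in\mathcal A^1.\tag{3}$$

**Proposition 4.2.** *Suppose $b\in\Gamma(X,\mathcal B^k)$ is locally of the form $\sum_Ia_I\prod_{i\in I}\Delta_i$, where $I$ runs over subsets of $\{1,\dots,s\}$ and $a_I\in A(C)$. Let $Z(b)$ be the cycle given locally by*
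$$\sum_I(a_I\cap[C])\times\{\eta_i=-\infty\text{ for }i\in I\}.$$
*Then $\operatorname{cl}(b)\cap[X]=\operatorname{cyc}Z(b)$.*

*Proof.* Put $j=d-k$. Stratify a chart by open cones and open faces of $\mathbb T^s$. Since $A(\Sigma^\sigma)$ vanishes above degree $\dim\Sigma^\sigma$, the germ of $b$ vanishes along strata of codimension less than $k$. So the support $Z$ of $b$ is polyhedral of dimension at most $j$, and it contains the support of $Z(b)$.

Both sides of the claim are functionals on $H^j(X,\Omega^j)$, induced by functionals on $H^j(Z,\Omega^j_X|_Z)$. We show that the latter agree. They are local: on classes with compact support in $Z\cap U$, they depend only on $U$ and $b|_U$. Since $\dim Z\le j$, the group $H^j(Z,\Omega_X^j|_Z)$ is spanned by classes supported in small neighbourhoods of generic points of $j$-dimensional strata.

Near such a point, $X$ is $\mathbb R^j\times|\Sigma'|\times\mathbb T^s$ and $Z$ is $\mathbb R^j\times\{o\}$, where $o=(0,-\infty,\dots,-\infty)$. Also $b=a\Delta_1\cdots\Delta_s$ with $a\in A^{\rm top}(\Sigma')$. The same local situation occurs in the compact tropical manifold
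$$X'=(\mathbb{TP}^1)^j\times\overline{\Sigma'}\times(\mathbb{TP}^1)^s,$$
where $\overline{\Sigma'}$ is the closure of $|\Sigma'|$ in its tropical toric variety. Indeed, $a$ extends to $\overline{\Sigma'}$ as a polynomial in the Cartier divisors $[\varphi_\rho]$. The extension vanishes away from the origin for degree reasons. So $b$ extends to $X'$ with support in $Z'=(\mathbb{TP}^1)^j\times\{o\}$.

The restriction $H^j(X',\Omega^j)\to H^j(Z',\Omega^j_{X'}|_{Z'})$ is surjective, because $H^{p,j}((\mathbb{TP}^1)^j)=0$ for $p\ne j$. It therefore suffices to prove the proposition on $X'$.

There, replace each $\Delta_i$ by $[\max(0,-\eta_i)]$. By (3), this changes $b$ by an exact section. On the cycle side it moves a point of $\mathbb{TP}^1$ from $-\infty$ to $0$, which preserves the homology class. Now $b$ is a polynomial in Cartier divisors, and (R5) applies. ∎

In particular, intersection products and cup products agree for all cycles that are locally products with $\mathbb T^s$.

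By (R1), (R3) and the chart independence of CSM cycles [LRS, §3], the local classes $c(S)$ glue to a section $\gamma\in\Gamma(X,\mathcal A)$. The CSM cycle of $C\times\mathbb T^s$ is by definition the sum of the CSM cycles of its sedentarity strata. Proposition 4.2 thus gives
$$c(X)=\operatorname{cl}\Bigl(\gamma\prod_i(1+\Delta_i)\Bigr),\qquad \operatorname{td}(X)=\operatorname{cl}\Bigl(\operatorname{td}(\gamma)\prod_i\frac{\Delta_i}{1-e^{-\Delta_i}}\Bigr).\tag{4}$$
These products are symmetric in the local branches, so they are global sections.

## 5. Random twists

The functions $\xi/m$ of Lemma 3.3 need not extend over $X$. We therefore work with all of them at once.

Fix $m\ge1$, and let $G=\mathcal L/(\mathbb R+m\mathcal L)$. Its stalks are finite groups. For $x'$ near $x$, the homomorphism $G_x\to G_{x'}$ is surjective, so it preserves uniform probability measures.

A *random section* of a sheaf $\mathcal F$ is a morphism of sheaves of sets $G\to\mathcal F$. On a centred chart at $x$, it is a family of sections $(f_\xi)_{\xi\in G_x}$ whose germ at each $x'$ depends only on the image of $\xi$ in $G_{x'}$. If $\mathcal F$ is a sheaf of $\mathbb Q$-vector spaces, the stalkwise average $\mathbb Ef$ is a global section of $\mathcal F$, by the surjectivity just noted.

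For example, $\xi/m$ is a random section of $\mathcal R/\mathcal L$. Let $\tau_1,\dots,\tau_s$ be the fractional parts of its boundary slopes at $x$. They are independent and uniformly distributed on $\{0,\frac1m,\dots,\frac{m-1}m\}$.

**Lemma 5.1.** *Every Čech $1$-cocycle $(g_{\mu\nu})$ of random sections of $\mathcal P_{\mathbb Z}$ is a coboundary after refining the cover. In particular, taking $m=1$, every line bundle comes from a Cartier divisor.*

*Proof.* Each point has nonnegative bump functions in $\mathcal P_{\mathbb Z}$ with arbitrarily small support. In a centred chart with coordinates $w_j$ on $C$, take
$$\max\bigl(0,\min\nolimits_{i,j}(\epsilon,\ \epsilon-|w_j|,\ -R-\eta_i)\bigr).$$
So we may assume that the cover $(U_\mu)$ is finite, that the $g_{\mu\nu}$ are bounded, and that there are bump functions $b_\mu$, compactly supported in $U_\mu$, with $\max_\mu b_\mu>0$ everywhere. On $U_\mu$, put
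$$f_\mu(x)=\max_{\nu:\,x\in U_\nu}\bigl(g_{\mu\nu}(x)+Nb_\nu(x)\bigr).$$
For a large integer $N$, terms with $b_\nu(x)=0$ never attain the maximum. Hence $f_\mu$ is a random section of $\mathcal P_{\mathbb Z}$, and $f_\mu-f_\nu=g_{\mu\nu}$. ∎

**Lemma 5.2.**

1. *There is a random section $\alpha$ of $\mathcal R$ with boundary slopes $\tau_i$ such that $\alpha_\xi-\xi/m\in\mathcal P_{\mathbb Z}+\mathcal L$.*
2. *For $\kappa\in[0,1]\cap\frac1m\mathbb Z$, there is a random section $\beta$ of $\mathcal P_{\mathbb Z}+\mathcal L$ whose $i$-th boundary slope is $1$ if $\tau_i<\kappa$ and $0$ otherwise.*

*Proof.* On a centred chart, choose a fan on $C$. With braces denoting fractional parts, put
$$\alpha_\xi=\sum_\rho\{\xi(v_\rho)/m\}\,\varphi_\rho-\sum_i\tau_i\eta_i,\qquad \beta_\xi=-\sum_{i:\,\tau_i<\kappa}\eta_i,$$
where $\xi(v_\rho)$ is the slope of $\xi$ along $v_\rho$.

These are random sections on the chart. Indeed, the image of $\xi$ in $G_{x'}$ determines all the $\tau_i$. It also determines $\xi(v_\rho)$ modulo $m$ whenever $\varphi_\rho$ has nonzero germ at $x'$.

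On overlaps, two local solutions have equal boundary slopes and differ by a random section of $\mathcal P_{\mathbb Z}$. Lemma 5.1 corrects them so that they glue. ∎

**Lemma 5.3.** *If $\psi$ is a random section of $\mathcal R$ with boundary slopes $u_i$, then*
$$\operatorname{cl}\bigl(\mathbb E\,e^{-[\psi]}\bigr)=\operatorname{cl}\bigl(\mathbb E\,e^{-\sum u_i\Delta_i}\bigr).$$

*Proof.* By (3), the two sections differ by
$$\partial\,\mathbb E\Bigl(d\psi\cdot\frac{e^{-\delta\psi}-1}{\delta\psi}\cdot e^{-\sum u_i\Delta_i}\Bigr).\qquad∎$$

## 6. Wall crossing

Exponentiating the chart coordinates makes $X$ a compact semialgebraic space. Rational polyhedral subsets become semialgebraic, and so do the exponentials of our piecewise affine functions. We use the standard Euler calculus of constructible functions, including its Fubini theorem [Sc].

Let $g$ be a continuous semialgebraic function and $h$ a constructible function. Define the Morse index
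$$\Phi_gh(x)=h(x)-\int_{B\cap\{g=g(x)-\epsilon\}}h\,d\chi,$$
where $B$ is a small closed ball around $x$ and $\epsilon>0$ is then taken sufficiently small. As usual for Milnor fibres, any semialgebraic system of balls gives the same value. The following is a form of Banchoff's critical point theorem [Ba].

**Lemma 6.1.** *On a compact semialgebraic space, $\int\Phi_gh\,d\chi=\int h\,d\chi$.*

*Proof.* Triangulate so that $g$ is affine and $h$ is constant on each open simplex [Co]. By linearity, assume that $h$ is the indicator function of an open simplex $\sigma$. Let $\sigma'$ be the open face spanned by the vertices of $\sigma$ at which $g$ is largest. Then $\Phi_gh=(-1)^{\dim\sigma-\dim\sigma'}\mathbf 1_{\sigma'}$, and both integrals equal $(-1)^{\dim\sigma}$. ∎

For $a\in\mathcal A_x$ and $f=f_0-\sum u_i\eta_i\in\mathcal R_x$, define
$$\chi_x(a;f)=\begin{cases}\chi_C(a;f_0-f_0(0))&\text{if all }u_i\in\mathbb Z,\\0&\text{otherwise,}\end{cases}\qquad\chi_x(a)=\chi_x(a;0).$$
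This depends only on $f$ modulo $\mathcal L$. For $f\in\mathcal P_{\mathbb Z}+\mathcal L$ we have
$$\chi_x(a;f)=\chi_x(a\,e^{[f]}).\tag{5}$$
By (2) and Lemma 3.2, the function $x\mapsto\chi_x(a;f)$ on a centred chart is independent of the $\eta_i$. It is also constant on the open cones of any good fan on which $a$ and $f_0$ are defined. In particular it is constructible.

**Proposition 6.2.** *Let $a\in\Gamma(X,\mathcal A)$, and let $f$ be a random section of $\mathcal R/\mathcal L$. Let $\psi$ be a random section of $\mathcal R$ with nonnegative boundary slopes, so that $\psi$ takes values in $(-\infty,\infty]$. For rational $t$, put*
$$h_t(x)=\chi_x(a;f+t\psi),\qquad J(t)=\int_X\mathbb Eh_t\,d\chi.$$
*Then $J$ is a step function with finitely many jumps in each bounded interval, all at rational points, and*
$$J(t^+)=J(t),\qquad J(t^-)=\int_X\mathbb E\bigl(h_t\mathbf 1_{\psi<\infty}\bigr)\,d\chi.$$

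*Proof.* Cover $X$ by finitely many centred charts, each with a good fan adapted to the data for all $\xi$. By Lemma 3.2, $h_t$ can change only when the slope of $f+t\psi$ along a ray, or a boundary slope, passes through an integer. This proves the first assertion.

We claim that, on each chart and for each $\xi$,
$$h_{t^+}=\Phi_\psi h_t,\qquad h_{t^-}=\Phi_{-\psi}h_t-h_t\mathbf 1_{\psi=\infty}.\tag{6}$$
Here $[-\infty,\infty]$ is identified with $[0,1]$ by $c\mapsto e^c/(1+e^c)$. We check (6) at a point $x$, using a centred chart at $x$ and the balls $B=\{\sum\varphi_\rho\le\epsilon_0\}\times[-\infty,-R]^s$.

*Case 1: $\psi(x)<\infty$.* All boundary slopes of $\psi$ at $x$ vanish. If $f_t=f+t\psi$ has a non-integral boundary slope, every term in (6) is zero. Otherwise we may treat $f_t$ and $\psi$ as conewise linear functions on $C$. For small $\epsilon>0$,
$$\mathcal O\lfloor f_t+\epsilon\psi\rfloor=\mathcal O\lfloor f_t\rfloor\prod_{\rho:\ f_t(v_\rho)\in\mathbb Z,\ \psi(v_\rho)<0}(1-z_\rho).$$
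Expand the product and apply Lemma 3.2. Writing $h_t(\sigma)$ for the value on the relative interior of $\sigma$, we obtain
$$h_{t^+}(x)=\sum_{\sigma:\ \psi<0\text{ on all rays of }\sigma}(-1)^{\dim\sigma}h_t(\sigma).\tag{7}$$
This is a half-space sum of the kind that appears in Wang's balancing condition.

To compare it with $\Phi_\psi h_t(x)$, intersect a nonzero open cone $\sigma$ with $\{\sum\varphi_\rho\le\epsilon_0,\ \psi=-\epsilon\}$.

- If $\psi$ is negative on all rays of $\sigma$, the result is an open simplex of dimension $\dim\sigma-1$.
- If $\psi$ is negative on none of them, the result is empty.
- Otherwise it is a relatively open convex set properly cut by a closed half-space, so its compactly supported Euler characteristic is zero.

Thus (7) equals $\Phi_\psi h_t(x)$. The same argument applies to $-\psi$.

*Case 2: $\psi(x)=\infty$.* Some boundary slope of $\psi$ is positive, so $h_{t^\pm}(x)=0$. Since $-\psi$ has a minimum at $x$, we have $\Phi_{-\psi}h_t(x)=h_t(x)$.

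For large $N$, the set $B\cap\{\psi=N\}$ projects onto $\{\sum\varphi_\rho\le\epsilon_0\}\subset C$. Its fibres are products of a closed simplex and a closed cube. As $h_t$ is independent of $\eta$ and constant on open cones, its integral over this set is $h_t(x)$. So $\Phi_\psi h_t(x)=0$. This proves (6).

Finally, consider the constructible function
$$H(x,c)=\mathbb E\bigl(h_t(x)\mathbf 1_{\psi(x)=c}\bigr)$$
on the compact space $X\times[-\infty,\infty]$, and let $g$ be the second projection. Locally on $X$, the function $H$ is a finite average of functions supported on the graphs of the $\psi_\xi$. Since $\Phi_{\pm g}$ is local and linear,
$$\Phi_{\pm g}H(x,c)=\mathbb E\bigl(\Phi_{\pm\psi}h_t(x)\,\mathbf 1_{\psi(x)=c}\bigr).$$
Lemma 6.1 and Fubini's theorem give $\int_X\mathbb E(\Phi_{\pm\psi}h_t)\,d\chi=J(t)$. Now average and integrate (6). ∎

## 7. Proofs of Theorems A and B

**Theorem 7.1.** *For every $a\in\Gamma(X,\mathcal A)$,*
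$$\int_X\chi_x(a)\,d\chi=\int_X\operatorname{cl}(a)\operatorname{td}(X).$$

*Proof.* Let $\operatorname{Err}(a)$ be the left side minus the right side. For each $m$, choose $\alpha$ as in Lemma 5.2 and put
$$\theta_m=\mathbb E\,e^{-[\alpha]}\in\Gamma(X,\mathcal A).$$
Its degree-zero term is $1$. We show that $\operatorname{Err}(a\theta_m)\to0$ as $m\to\infty$.

*The left side.* Apply Proposition 6.2 with $f=\xi/m-\alpha$ and $\psi=\alpha$. The boundary slopes of $f+t\alpha$ are congruent to $t\tau_i$ modulo $\mathbb Z$. Where $\alpha=\infty$, some $\tau_i$ lies in $(0,1)$, so $h_t=0$ there for $0<t\le1$. Hence $J(0)=J(1)$. By (5), this says
$$\int_X\chi_x(a\theta_m)\,d\chi=\int_X\mathbb E\,\chi_x(a;\xi/m)\,d\chi.$$

The integrands on the right are constant on the pieces of a finite partition of $X$ that does not depend on $m$. We may therefore take the limit pointwise. If $s(x)=0$, the limit is $\deg(a\operatorname{td}(\gamma))_x$ by Lemma 3.3. If $s(x)>0$, the integrand is $m^{-s(x)}$ times the convergent average of Lemma 3.3, so it tends to zero. The limit of the integral is thus the degree of the zero-cycle associated with $a\operatorname{td}(\gamma)$. By Proposition 4.2, it equals $\int_X\operatorname{cl}(a\operatorname{td}(\gamma))$.

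*The right side.* By Lemma 5.3 and the independence of the $\tau_i$,
$$\operatorname{cl}(\theta_m)=\operatorname{cl}\Bigl(\prod_i\frac1m\sum_{k=0}^{m-1}e^{-k\Delta_i/m}\Bigr)\longrightarrow\operatorname{cl}\Bigl(\prod_i\frac{1-e^{-\Delta_i}}{\Delta_i}\Bigr).$$
The convergence holds because, in each degree, these are polynomials in the global sections $\sum_i\Delta_i^k$ whose coefficients converge. By (4), $\int_X\operatorname{cl}(a\theta_m)\operatorname{td}(X)$ also tends to $\int_X\operatorname{cl}(a\operatorname{td}(\gamma))$.

So $\operatorname{Err}(a\theta_m)\to0$. We finish by downward induction on the degree of a homogeneous section $a$, noting that $\mathcal A^k=0$ for $k>d$. If $\operatorname{Err}$ vanishes in all higher degrees, then $\operatorname{Err}(a)=\operatorname{Err}(a\theta_m)$ for every $m$. Hence $\operatorname{Err}(a)=0$. ∎

**Proof of Theorem A.** If $D$ has local equations $f$, take $a=e^{[f]}$ in Theorem 7.1. For $D=0$ the integrand is $1$, and its integral is $\chi(X)$ because $X$ is compact. ∎

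**Proof of Theorem B.** Let $y>0$ be rational and put $\kappa=y/(1+y)$. Choose $m$ with $m\kappa\in\mathbb Z$, and take $\beta$ from Lemma 5.2. Its boundary slopes are independent, and each equals $1$ with probability $\kappa$.

Apply Proposition 6.2 with $f=0$ and $\psi=\beta$. For $-1<t<0$, the function $h_t$ vanishes where $\beta=\infty$. Hence $J(0^-)=J(-1)$. Evaluating $J(-1)$ by (5), Theorem 7.1 and Lemma 5.3 gives
$$\int_X(1-\kappa)^{s(x)}\chi_x(a)\,d\chi=\int_X\operatorname{cl}\Bigl(a\prod_i(1-\kappa+\kappa e^{-\Delta_i})\Bigr)\operatorname{td}(X).\tag{8}$$

Let $\Psi$ be the multiplicative characteristic class of the series $1-\kappa+\kappa e^{-t}=(1+ye^{-t})/(1+y)$, and take $a=\Psi(\gamma)$. By (4), the right side of (8) is
$$(1+y)^{-d}\sum_py^p\int_X\operatorname{ch}(\Omega^p)\operatorname{td}(X).$$
Locally $a=(1+y)^{-r}\lambda_yS^\vee$ with $r=d-s(x)+1$. By Lemma 3.1, (R3) and (R4),
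$$\chi_x(a)=(1+y)^{s(x)-d}\sum_py^p\dim\Omega^p_x.$$
So the left side of (8) is
$$(1+y)^{-d}\sum_py^p\int_X\dim\Omega^p_x\,d\chi=(1+y)^{-d}\sum_py^p\chi(X,\Omega^p).$$
This holds for infinitely many $y$, so the coefficients of $y^p$ agree. ∎

## 8. Proof of Theorem C

A divisor in moderate position has no component in the boundary of $X$, since along such a component the two local cones would coincide. By the definition of a submanifold [LRS, §2], each $x\in D$ therefore has a centred chart in which
$$X=B(M)\times\mathbb T^s,\qquad D=B(N)\times\mathbb T^s,$$
with $N$ a loopless quotient of $M$ of rank $r-1$. We take the rays of Bergman fans to be the indicator vectors of flats.

Let $\mathcal M$ be the set of flats $F$ of $M$ with $\operatorname{rk}_NF<\operatorname{rk}_MF$. We use three standard facts [Ox, Chapter 7; FR].

- The set $\mathcal M$ is a modular cut: it is upward closed and closed under intersections of modular pairs.
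- A flat of $M$ fails to be a flat of $N$ exactly when it lies outside $\mathcal M$ and is covered by a member of $\mathcal M$.
- The lineality space of a Bergman support is spanned by the indicator vectors of the connected components.

Let $E_1,\dots,E_c$ be the components of $M$, and put $F_i=E\setminus E_i$. Suppose that $F_i$ is neither in $\mathcal M$ nor covered by a member of $\mathcal M$. Then $F_i$ is a flat of $N$, and $N|F_i=M|F_i$. At a small positive multiple of its indicator vector, the local matroids of $X$ and $D$ are
$$M|F_i\oplus M|E_i\qquad\text{and}\qquad M|F_i\oplus N/F_i.$$
The second has at least as many components as the first. This contradicts moderate position.

So for each $i$ there is a flat $A_i\subset E_i$ of rank at most one with $F_i\cup A_i\in\mathcal M$. Choose $A_i=\emptyset$ whenever possible. Successive intersections of modular pairs show that $A=\bigcup A_i$ lies in $\mathcal M$.

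Every $F\in\mathcal M$ contains $A$. Otherwise $A_i\not\subset F$ for some $i$. Then $F_i\cup F$ and $F_i\cup A_i$ form a modular pair with intersection $F_i$, so $F_i\in\mathcal M$, contrary to the choice of $A_i$.

Thus $\mathcal M$ consists of the flats containing $A$. Choose elements $e_1,\dots,e_k$, one from each nonempty $A_i$. They lie in distinct components, and $k\ge2$ because $N$ is loopless. The flats of $N$ are the flats of $M$ that do not contain exactly $k-1$ of these elements. Therefore
$$B(N)=\{w\in B(M):\min(w_{e_1},\dots,w_{e_k})\text{ is attained at least twice}\}.$$

The coordinates $w_{e_j}-w_{e_1}$ split off a factor $\mathbb R^{k-1}$ of the lineality space. So $B(M)\cong C'\times\mathbb R^{k-1}$, and $B(N)$ corresponds to $C'$ times the standard tropical hyperplane. By multiplicativity,
$$\chi_x(D)=\chi(\mathbb P^{k-1},\mathcal O(1))=k.$$
The complement of $D$ in a small conical neighbourhood of $x$ has exactly $k$ components, each contractible.

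Let $\iota:X\setminus D\to X$ be the inclusion. We have shown that $\chi_x(D)$ is the Euler characteristic of the stalk $(R\iota_*\mathbb Q)_x$ for $x\in D$. For $x\notin D$, both numbers are $1$. Theorem A now gives
$$\operatorname{RR}(X;D)=\chi(X,R\iota_*\mathbb Q)=\chi(X\setminus D).\qquad∎$$
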